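# Random groups are cubulated at every density below 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random group in Gromov's density model at any density $d<1/4$ acts freely and cocompactly on a CAT(0) cube complex and is virtually special. In particular it is residually finite, is linear over $\mathbb Z$, and has the Haagerup property. These conclusions were known for $d<1/6$. We also prove property (T) at the critical density $d=1/4$. Thus the thresholds for cubulation, the Haagerup property and property (T) coincide, and these three properties are decided at every density below $1/2$.

## 1. Introduction

Fix $n\ge2$ and put $q=2n-1$. A *random group at density $d$* is $\Gamma=\langle s_1,\dots,s_n\mid R\rangle$, where $R$ is a uniformly random set of $\lfloor q^{d\ell}\rfloor$ cyclically reduced words of length $\ell$. A property holds *asymptotically almost surely* (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$. For $d<1/2$ the group is a.a.s. infinite, torsion-free and hyperbolic [Gr, Ol04].

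### Previous results

Ollivier and Wise [OW] proved that for $d<1/6$ the group a.a.s. acts freely and cocompactly on a CAT(0) cube complex. By Agol's theorem [Ag] it is then *virtually special*: a subgroup of finite index is the fundamental group of a compact special cube complex. To our knowledge, $1/6$ has remained the best bound for cubulation, the Haagerup property, linearity and residual finiteness.

Actions on cube complexes with unbounded orbits, not known to be proper, were obtained for $d<1/5$ by Ollivier and Wise [OW], for $d<5/24$ by Mackay and Przytycki [MP], for $d<3/14$ by Montee [Mo], and for $d<1/4$ by Ashcroft [As].

In the other direction, property (T) was proved for $d>1/3$ by Żuk and by Kotowski and Kotowski [Żu, KK]. Oppenheim [Op] recently proved it for $d>1/4$, leaving $d=1/4$ open.

Whether the Haagerup property persists up to the threshold for (T) is a question discussed by Ollivier [Ol05, §IV.c] and asked explicitly in [As].

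### New results

**Theorem A.** *For every $n\ge2$ and $0<d<1/4$, a random group at density $d$ a.a.s. is virtually special and acts freely and cocompactly on a CAT(0) cube complex.*

Consequently it embeds in some $\mathrm{GL}_m(\mathbb Z)$, is residually finite, and has separable quasiconvex subgroups [HaW]. It also has the Haagerup property [CMV].

**Theorem B.** *Let $R$ be a uniformly random set of $\rho=\rho(\ell)$ cyclically reduced words of length $\ell$. If $\rho\,\ell\,q^{-\ell/4}\to\infty$, then $\langle s_1,\dots,s_n\mid R\rangle$ a.a.s. has property (T). In particular this holds at density $d=1/4$.*

So a random group is cubulated if $d<1/4$ and has property (T) if $d\ge1/4$. The proofs do not use the main theorems of [As] or [Op].

Theorem A follows from a deterministic criterion. Throughout, a *cell* of $X$ means a 2-cell, and $E(Y)$ is the set of edges lying on the cells of a set $Y$.

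**Theorem C.** *For all $0<\varepsilon\le1$ and $D>0$ there is $K$ with the following property. Let $\Gamma$ act freely, cellularly and cocompactly on a contractible 2-complex $X$ in which every cell is attached along an embedded cycle of $4k$ edges. Suppose that:*

- **(H1)** *the graph $X^{(1)}$ is $Dk$-hyperbolic;*
- **(H2)** *every mod 2 cycle $z$ in $X^{(1)}$ is the boundary of a set of at most $|z|/(2k)$ cells;*
- **(H3)** *every set $Y$ of at most $K$ cells satisfies $|E(Y)|\ge(3+\varepsilon)k|Y|$.*

*Then $\Gamma$ is virtually special and acts freely and cocompactly on a CAT(0) cube complex.*

### Method

Ollivier and Wise build walls by joining antipodal edges of cells. These walls intersect themselves when $d>1/5$. Mackay and Przytycki [MP] proposed grouping heavily overlapping cells into *tiles* and re-pairing the edges so that the walls in each tile are *balanced*. We use their notion of balance, and our re-pairing generalizes their reflections. They identified two obstacles to reaching $1/4$: tiles may share cells, and no construction of balanced walls on a general tile was known.

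We remove the first obstacle in §2 by defining tiles through a partition inequality, in the manner of the Tutte–Nash-Williams tree-packing condition. Maximal tiles are then disjoint. We remove the second in §§3–4 by adding one cell at a time and using supermodularity to locate the walls that must be moved.

In §5 we avoid having to prove that these walls give a proper action. A homological argument shows that the vertex stabilizers of the dual cube complex are free, and a theorem of Groves and Manning [GM] finishes the proof. That theorem was applied to the square model of random groups by Duong [Duo].

Theorem A is deduced in §6. Theorem B is proved in §7, which is independent of the other sections.

## 2. Tiles

In §§2–5 we assume the hypotheses of Theorem C. The group $\Gamma$ is hyperbolic. It is torsion-free because it acts freely on a finite-dimensional contractible complex.

### Constants

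Put $N=\lfloor1/\varepsilon\rfloor$. Apply the local-to-global principle for quasigeodesics [CDP, Ch. 3] after rescaling the metric by $1/k$. It gives $M_0$ and $\lambda\ge1$, depending only on $\varepsilon$ and $D$, with the following property. If points $z_0,\dots,z_p$ of a $Dk$-hyperbolic geodesic space satisfy
$$\varepsilon k|i-j|\le\operatorname{dist}(z_i,z_j)\le4Nk|i-j|\quad\text{whenever }|i-j|\le M_0,$$
then
$$\operatorname{dist}(z_0,z_p)\ge(p/\lambda-\lambda)k.\tag{1}$$
Fix an integer $M\ge\max\{M_0,\,N,\,\lambda(\lambda+4N)\}$ and set $K=6MN$.

### Counting edges

For a finite set $Y$ of cells define
$$\delta(Y)=|E(Y)|-3k|Y|,\qquad s(Y)=k-\delta(Y).$$
A single cell has $\delta=k$ and $s=0$. By (H3),
$$\delta(Y)\ge\varepsilon k|Y|>0\qquad\text{if }1\le|Y|\le K.\tag{2}$$
The function $Y\mapsto|E(Y)|$ is submodular, so $s$ is supermodular:
$$s(Y\cup Y')+s(Y\cap Y')\ge s(Y)+s(Y').$$

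For a family $\mathcal S=\{Y_1,\dots,Y_p\}$ of disjoint sets of cells with union $Y$, write $E(\mathcal S)=E(Y)$. Define its *overlap* by
$$\operatorname{ov}(\mathcal S)=\sum_i|E(Y_i)|-|E(Y)|=\sum_i\delta(Y_i)-\delta(Y).$$
Then
$$s(Y)-\sum_is(Y_i)=\operatorname{ov}(\mathcal S)-(p-1)k.\tag{3}$$
A set of cells is *connected* if the union of its closed cells is connected.

**Definition.** A *tile* is a nonempty set $T$ of at most $K$ cells such that $s(T)>\sum_is(Y_i)$ for every partition of $T$ into at least two nonempty sets $Y_i$.

Single cells are tiles. Let $T$ be a tile and $\emptyset\ne Y\subseteq T$. Partitioning $T$ into $Y$ and single cells gives
$$s(Y)\le s(T).\tag{4}$$
In particular $s(T)\ge0$. Hence $\delta(T)\le k$, and $|T|\le N$ by (2). If $Y\ne T$, then (3) gives
$$|E(Y)\cap E(T\setminus Y)|>k.\tag{5}$$
So tiles are connected.

**Lemma 1.** *Let $Z$ be any set of cells. The maximal tiles contained in $Z$ partition $Z$. If $T_1,\dots,T_p$ are distinct maximal tiles of $Z$, with $p\ge1$, and their union $Y$ has at most $K$ cells, then*
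$$s(Y)\le\sum_is(T_i),\qquad\text{equivalently}\qquad\operatorname{ov}(\{T_1,\dots,T_p\})\le(p-1)k.$$

*Proof.* Call a partition of a finite set $V$ of cells *optimal* if it maximizes the sum of $s$ over its parts. We claim that every tile $T\subseteq V$ lies in a single part of every optimal partition.

Suppose instead that the parts meeting $T$ are $Y_1,\dots,Y_r$, with $r\ge2$. Add these parts to $T$ one at a time. Supermodularity gives
$$s(Y_1\cup\dots\cup Y_r)\ge s(T)+\sum_i\bigl(s(Y_i)-s(T\cap Y_i)\bigr)>\sum_is(Y_i).$$
This contradicts optimality and proves the claim.

If tiles $T,T'$ share a cell, the claim shows that the only optimal partition of $T\cup T'$ is the trivial one. Since $|T\cup T'|\le2N\le K$, the union is a tile. Tiles have bounded size, so the maximal tiles partition $Z$.

Finally, take an optimal partition of $Y$ with as many parts as possible. Each part is a tile, since otherwise it could be subdivided without decreasing the sum. Each $T_i$ lies in one part, and equals that part by maximality. So $\{T_1,\dots,T_p\}$ is optimal. ∎

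### Chains

When measuring distances in $X^{(1)}$, we identify an edge with its midpoint. A *chain* is a finite set of half-edges, and chains are added mod 2. Its length $|\beta|$ is half the number of its half-edges. A chain with boundary $x+y$ has length at least $\operatorname{dist}(x,y)$. A chain with zero boundary consists of whole edges, so (H2) applies to it.

A chain is *carried by* $Y$ if it lies in the edges of $E(Y)$. For a finite set $I$ of cells, $\partial I$ denotes the sum of their boundaries.

If $Y_1,\dots,Y_p$ are disjoint and $\beta_i$ is carried by $Y_i$, then
$$\Bigl|\sum_i\beta_i\Bigr|\ge\sum_i|\beta_i|-2\operatorname{ov}(\{Y_1,\dots,Y_p\}).\tag{6}$$
Indeed, if a half-edge lies in $r\ge1$ of the sets $E(Y_i)$, then at most $2(r-1)$ of its occurrences cancel.

**Lemma 2.** *Let $T_1,\dots,T_p$ be disjoint tiles with union $Y$. Let $z_0,\dots,z_p$ be edges with $z_{i-1},z_i\in E(T_i)$. Every chain $\gamma$ with boundary $z_0+z_p$ can be written as*
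$$\gamma=\beta_1+\dots+\beta_p+\partial I,\tag{7}$$
*where $\beta_i$ is carried by $T_i$ and has boundary $z_{i-1}+z_i$, and $I$ is a set of cells disjoint from $Y$. One can arrange that $|I|\le2|Y|+|\gamma|/(2k)$, which gives $|I|\le4|Y|$ if $\gamma$ is a geodesic. Every expression of the form (7) satisfies*
$$|\gamma|\ge\sum_i\bigl(|\beta_i|-2\delta(T_i)\bigr)+2k|I|+2\delta(Y\cup I).\tag{8}$$

*Proof.* Choose a path $\alpha_i$ from $z_{i-1}$ to $z_i$ carried by $T_i$. The cycle $\gamma+\sum\alpha_i$ has length at most $|\gamma|+4k|Y|$. By (H2) it equals $\partial F$ with $|F|\le2|Y|+|\gamma|/(2k)$. Put $\beta_i=\alpha_i+\partial(F\cap T_i)$ and $I=F\setminus Y$. If $\gamma$ is a geodesic, then $|\gamma|\le4k|Y|$ because $Y$ is connected.

For (8), apply (6) to the family consisting of the $T_i$ and the single cells of $I$. Its overlap is $\sum\delta(T_i)+k|I|-\delta(Y\cup I)$, and each cell boundary has length $4k$. ∎

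## 3. Galleries through balanced tiles

A *matching* on a cell is a partition of its $4k$ edges into pairs, called *chords*. Suppose that every cell of a set $Z$ has a matching. A *gallery in $Z$* is a sequence
$$x_0,\ C_1,\ x_1,\ \dots,\ C_r,\ x_r\qquad(r\ge1),$$
where $C_i\in Z$, the pair $\{x_{i-1},x_i\}$ is a chord of $C_i$, and $C_i\ne C_{i+1}$. Its *ends* are $x_0$ and $x_r$.

**Definition.** A tile $T$, with matchings on its cells, is *balanced* if every gallery in $T$ has pairwise distinct cells and has ends at distance at least $2k-s(T)$ in $X^{(1)}$.

The number $2k-s(T)=2\delta(T)+s(T)$ is the balance defined in [MP].

A gallery in $Z$ splits into maximal *runs*, each lying in one maximal tile of $Z$. The resulting sequence of maximal tiles is its *itinerary*.

**Lemma 3.** *Suppose that every maximal tile of $Z$ is balanced. Consider a gallery in $Z$ with ends $x,y$ and itinerary $T_1,\dots,T_p$, where $p\le M$. Put $Y=\bigcup T_i$.*

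1. *The tiles $T_i$ are distinct.*
2. *We have $\operatorname{dist}(x,y)\ge\varepsilon kp$ and $\operatorname{dist}(x,y)\ge\min\{2k,\,2k-s(Y)\}$.*
3. *Let $U$ be a connected set of at most $N$ cells of $X$, disjoint from $Y$, with $s(U)\ge0$. Then $x$ and $y$ do not both lie in $E(U)$.*

*Proof.* We first prove parts 2 and 3 for galleries satisfying part 1. Let $x=z_0,\dots,z_p=y$ be the ends of the runs. In any expression (7), balance gives $|\beta_i|\ge2\delta(T_i)+s(T_i)$. So (8) gives
$$|\gamma|\ge\sum_is(T_i)+2k|I|+2\delta(Y\cup I).$$
If $I=\emptyset$, Lemma 1 yields
$$|\gamma|\ge s(Y)+2\delta(Y)=k+\delta(Y)=2k-s(Y).$$
If $I\ne\emptyset$, then $|\gamma|\ge2k+2\delta(Y\cup I)$. By (2), in both cases
$$|\gamma|\ge k+\delta(Y\cup I)\qquad\text{provided }|Y\cup I|\le K.\tag{9}$$

For part 2, take $\gamma$ to be a geodesic. Then $|Y\cup I|\le5MN\le K$, and both bounds follow from these estimates and (2).

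For part 3, suppose $x,y\in E(U)$, and join them by a chain $\gamma$ carried by $U$. Write it as in (7), with $|I|\le2MN+2N$. Put $I'=I\setminus U$. The chain
$$\gamma+\partial(I\cap U)=\sum_i\beta_i+\partial I'$$
is carried both by $U$ and by $Y\cup I'$. Applying (9) to it gives
$$|E(U)\cap E(Y\cup I')|\ge k+\delta(Y\cup I').$$
Therefore
$$\delta(U\cup Y\cup I')=\delta(U)+\delta(Y\cup I')-|E(U)\cap E(Y\cup I')|\le\delta(U)-k\le0.$$
This set has at most $3N+3MN\le K$ cells, contradicting (2).

It remains to prove part 1. Suppose $T_i=T_j$ with $i<j$ and $j-i$ minimal. Then $j\ge i+2$. The subgallery with itinerary $T_{i+1},\dots,T_{j-1}$ has distinct tiles, all disjoint from $T_i$. Both its ends lie in $E(T_i)$. This contradicts the case of part 3 already proved. ∎

## 4. Every tile can be balanced

**Lemma 4.** *Every tile $T$ with at least two cells contains a cell $C$ such that $E(C)\cap E(T\setminus\{C\})$ is an arc of fewer than $2k$ consecutive edges of $C$.*

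*Proof.* An edge lying on $r\ge2$ cells of $T$ satisfies $r\le2(r-1)$. Hence
$$\sum_{C\in T}|E(C)\cap E(T\setminus\{C\})|\le2\bigl(4k|T|-|E(T)|\bigr)=2\bigl(k|T|-\delta(T)\bigr)<2k|T|.$$
Choose $C$ whose term is less than $2k$. Put $Z=T\setminus\{C\}$ and $A=E(C)\cap E(Z)$. By (5), each component of $Z$ shares more than $k$ edges with $C$. So $Z$ is connected.

Next, every cycle $z$ carried by $T$ bounds a subset of $T$. To see this, use (H2) to write $z=\partial F$ with $|F|\le2|T|$, and put $I=F\setminus T$. Each edge of $E(I)\setminus E(T)$ lies on at least two cells of $I$, so there are at most $2k|I|$ such edges. Thus $\delta(T\cup I)\le k-k|I|$, and (2) forces $I=\emptyset$.

Now let $x,y$ be distinct edges of $A$. Join them by a path carried by $Z$, and also by an arc $\alpha$ of $\partial C$. The sum bounds a subset of $T$, so either $\alpha$ or $\alpha+\partial C$ is carried by $Z$. Thus one of the two arcs of $\partial C$ between $x$ and $y$ lies in $A$. Hence $A$ is an arc. ∎

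**Proposition 5.** *The cells of any tile $T$ can be given matchings that make $T$ balanced.*

*Proof.* We use induction on $|T|$. Choose $C$ as in Lemma 4 and put $Z=T\setminus\{C\}$. Number the edges of $C$ cyclically as $u_j$, $j\in\mathbb Z/4k$, so that
$$E(C)\cap E(Z)=\{u_1,\dots,u_t\},\qquad t<2k.$$
The argument includes the base case $T=\{C\}$, with $Z=\emptyset$ and $t=0$.

Let $\mathcal T$ be the family of maximal tiles of $Z$. By induction, make each of them balanced. Since $|Z|<N\le M$, part 1 of Lemma 3 shows that no gallery in $Z$ has as many as $N$ runs. So Lemma 3 applies to every gallery in $Z$.

It remains to choose a matching on $C$. Put
$$\Delta=s(T)-\sum_{T'\in\mathcal T}s(T'),\qquad\text{so that }0\le\Delta\le s(T).$$

**Step 1: locating the edges that must be moved.** For $0\le j\le t$ let $A_j=\{u_1,\dots,u_j\}$. For $\mathcal S\subseteq\mathcal T$ define
$$\begin{aligned}f_j(\mathcal S)&=\operatorname{ov}(\mathcal S)+|E(\mathcal S)\cap A_j|-k|\mathcal S|\\&=\sum_{T'\in\mathcal S}\bigl(|E(T')|-k\bigr)-|E(\mathcal S)\setminus A_j|.\end{aligned}$$
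The second expression shows that $f_j$ is supermodular. Also $f_j(\emptyset)=0$.

Let $m_j=\max_{\mathcal S}f_j(\mathcal S)$. Clearly $m_j-m_{j-1}\in\{0,1\}$. Lemma 1 gives $f_j(\mathcal S)\le j-k$ for $\mathcal S\ne\emptyset$, so $m_j=0$ for $j\le k$. By (3),
$$f_t(\mathcal S)=s\Bigl(\{C\}\cup\bigcup\mathcal S\Bigr)-\sum_{T'\in\mathcal S}s(T').\tag{10}$$
Partition $T$ into $\{C\}\cup\bigcup\mathcal S$ and the members of $\mathcal T\setminus\mathcal S$. Since $T$ is a tile, we get $f_t(\mathcal S)\le\Delta$, with equality for $\mathcal S=\mathcal T$. Thus $m_t=\Delta$, and the sequence $m_j$ increases at exactly $\Delta$ indices
$$k<j_1<\dots<j_\Delta\le t,\qquad m_{j_i}=i.$$

*Claim. Suppose a gallery in $Z$ starts at $u_j$, and let $\mathcal S$ be the set of tiles in its itinerary. If $f_j(\mathcal S)>0$, then $j=j_i$ for some $i$, and consequently $f_j(\mathcal S)\le i$.*

Choose $\mathcal S_0\subseteq\mathcal S$ minimal under inclusion with $f_j(\mathcal S_0)>0$. Put $U=\{C\}\cup\bigcup\mathcal S_0$. By (10), $s(U)\ge f_t(\mathcal S_0)>0$.

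The set $U$ is connected. Otherwise let $\mathcal S_1$ consist of the tiles in a component not containing $C$. Lemma 1 gives
$$f_j(\mathcal S_0)-f_j(\mathcal S_0\setminus\mathcal S_1)=\operatorname{ov}(\mathcal S_1)-k|\mathcal S_1|<0,$$
contrary to minimality.

The first tile of the itinerary belongs to $\mathcal S_0$. Otherwise, the part of the gallery before its first run in a tile of $\mathcal S_0$ would have both ends in $E(U)$ and an itinerary disjoint from $U$. Part 3 of Lemma 3 forbids this. Hence $u_j\in E(\mathcal S_0)$.

Suppose $m_j=m_{j-1}$, and let $\mathcal R$ maximize $f_{j-1}$. Then $\mathcal R$ also maximizes $f_j$, and $u_j\notin E(\mathcal R)$. So $\mathcal R\cap\mathcal S_0$ is a proper subset of $\mathcal S_0$, and $f_j(\mathcal R\cap\mathcal S_0)\le0$. Supermodularity now gives
$$f_j(\mathcal R\cup\mathcal S_0)\ge f_j(\mathcal R)+f_j(\mathcal S_0)>m_j.$$
This contradiction proves the claim.

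**Step 2: the matching.** Write the numbers $k+1,\dots,t$ in a list, with $j$ in place $j$. For $i=1,\dots,\Delta$ in turn, move the entry $j_i$ to the left past $i-1$ entries. This is possible because, just before move $i$, that entry is still in place $j_i\ge k+i$.

Let $\sigma(j)$ be the final place of $j$. Each move shifts each of the other entries to the right by at most one place. Therefore
$$|\sigma(j)-j|\le\Delta,\qquad\sigma(j_i)\le j_i-(i-1)+(\Delta-i).\tag{11}$$

Repeat Step 1 and this construction with the numbering of the arc reversed by $j\mapsto t+1-j$. In the original numbering, this defines $\sigma$ on $\{1,\dots,t-k\}$. That set is disjoint from $\{k+1,\dots,t\}$ because $t<2k$. Let $\sigma$ fix the remaining elements of $\{1,\dots,2k\}$. The first inequality in (11) then holds for all $j$.

Define the chords of $C$ to be
$$\{u_j,\ u_{\sigma(j)+2k}\},\qquad1\le j\le2k.$$
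Thus $u_j$ is paired with the antipode of $u_{\sigma(j)}$.

For every gallery in $Z$ starting at $u_j$, with set of tiles $\mathcal S$, we have
$$\sigma(j)-j\le\Delta+1-2f_j(\mathcal S).\tag{12}$$
If $f_j(\mathcal S)\le0$, this follows from the first inequality in (11). Otherwise it follows from the claim and the second inequality. The corresponding statement holds for the reversed numbering.

**Step 3: checking balance.** Every chord of $C$ has an end outside $E(Z)$. So $C$ can occur in a gallery in $T$ only as its first or last cell. It cannot occur twice, by part 3 of Lemma 3 with $U=\{C\}$. Together with part 1 of Lemma 3 and the balance of the tiles in $\mathcal T$, this shows that every gallery in $T$ has distinct cells.

A gallery avoiding $C$ has ends at distance at least $2k-s(T)$, by part 2 of Lemma 3 and (4).

Any other gallery, after reversal if necessary, starts at $y=u_{\sigma(j)+2k}$ and crosses $C$ to $u_j$. It then either stops or continues as a gallery in $Z$. Let $\mathcal S=\{T_1,\dots,T_p\}$, with $p\ge0$, be the tiles of this continuation. Let $\gamma$ be a geodesic between the ends of the whole gallery. Lemma 2, applied to $\{C\},T_1,\dots,T_p$, gives
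$$\gamma=\beta_0+\beta_1+\dots+\beta_p+\partial I,\qquad|I|\le4N.$$
Here $|\beta_i|\ge2k-s(T_i)\ge2\delta(T_i)$ for $i\ge1$. The chain $\beta_0$ is one of the two arcs of $\partial C$ between $u_j$ and $y$, so
$$|\beta_0|\ge2k-\Delta\ge2k-s(T).$$

If $I\ne\emptyset$, then (8) and (2) give $|\gamma|\ge|\beta_0|-2k+2k|I|\ge|\beta_0|$, as required. If $I=\emptyset$ and $p=0$, then $\gamma=\beta_0$.

Finally, suppose $I=\emptyset$ and $p\ge1$. By symmetry, assume that $\beta_0$ leaves $u_j$ in the direction of decreasing indices. Then $|\beta_0|=2k+j-\sigma(j)$. This arc meets $E(\mathcal S)$ only within $A_j$, and it contains only half of the edge $u_j\in E(\mathcal S)$. Using (6) and then (12), we get
$$\begin{aligned}|\gamma|&\ge|\beta_0|+\Bigl|\sum_{i\ge1}\beta_i\Bigr|-2\Bigl(|E(\mathcal S)\cap A_j|-\tfrac12\Bigr)\\&\ge2k+j-\sigma(j)+\sum_{i\ge1}\bigl(2k-s(T_i)\bigr)-2\operatorname{ov}(\mathcal S)-2|E(\mathcal S)\cap A_j|+1\\&=2k-\sum_{i\ge1}s(T_i)+j-\sigma(j)+1-2f_j(\mathcal S)\\&\ge2k-\sum_{i\ge1}s(T_i)-\Delta\\&\ge2k-s(T).\end{aligned}$$
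Thus $T$ is balanced. ∎

## 5. Proof of Theorem C

### The walls

By Lemma 1, the maximal tiles of $X$ form a $\Gamma$-invariant partition of its cells. The stabilizer of a tile is finite, hence trivial. Apply Proposition 5 to one maximal tile in each orbit, and translate. This gives $\Gamma$-invariant matchings for which every maximal tile is balanced.

Form the graph whose vertices are the edge midpoints of $X$ and whose edges are the chords of all cells. Draw the chords equivariantly as arcs in their cells. A *wall* is a connected component of this graph. Nontrivial paths without backtracking in walls are exactly the galleries in $X$.

**Proposition 6.** *Every wall is a quasi-isometrically embedded tree and contains at most one chord of each cell.*

*Proof.* Consider a gallery with $p$ runs, and let $z_0,\dots,z_p$ be the ends of the runs. Consecutive points $z_i$ are at distance at most $4Nk$. Part 2 of Lemma 3 supplies the local lower bound, so (1) holds. Each run has at most $N$ cells. Hence galleries are uniform quasigeodesics.

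If the first and last tiles of the itinerary coincide, then $\operatorname{dist}(z_0,z_p)\le4Nk$. By (1), $p\le\lambda(\lambda+4N)\le M$, and part 1 of Lemma 3 forces $p=1$. Applying this to subgalleries shows that no itinerary repeats a tile. By balance, no gallery repeats a cell. A cycle in a wall, or two chords of one cell in the same wall, would give a gallery that does. ∎

Let $W$ be a wall. The edges of $X$ crossed by $W$ form a mod 2 cocycle, since each cell contains zero or two of them. This cocycle is a coboundary. So $W$ divides $X$ into two closed halfspaces whose intersection is $W$.

Each edge midpoint lies on exactly one wall. Hence there are finitely many orbits of walls, and the stabilizer of $W$ acts freely and cocompactly on $W$. By Proposition 6, this stabilizer is quasiconvex in $\Gamma$.

Let $\mathcal C$ be the CAT(0) cube complex dual to the walls [Sa95], and fix a vertex $o$ of $X$. A vertex of $\mathcal C$ chooses one halfspace for each wall, and all but finitely many of the chosen halfspaces contain $o$. The hyperplane stabilizers of $\mathcal C$ are the wall stabilizers. Since these are quasiconvex and there are finitely many orbits of walls, $\Gamma$ acts cocompactly on $\mathcal C$ ([Sa97, Theorem 3.1]; see also [HrW, §7]).

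We use the following result.

**Theorem** (Groves–Manning [GM, Theorems A and D]). *Let a hyperbolic group act cocompactly on a CAT(0) cube complex with quasiconvex hyperplane stabilizers. Then the stabilizers of all cubes are quasiconvex. If they are also virtually special, then the group is virtually special.*

### Vertex stabilizers

Write $H_*^{\mathrm{lf}}$ for locally finite homology with $\mathbb F_2$ coefficients.

**Lemma 7.** *Let a group act freely, cellularly and cocompactly on CW complexes $L$ and $B$, with $L$ contractible. Every equivariant map $f:L\to B$ is injective on $H_*^{\mathrm{lf}}$.*

*Proof.* The actions are free and $L$ is contractible. So there is an equivariant map $g:B\to L$, and $gf$ is equivariantly homotopic to the identity. By cocompactness, these maps and the homotopy are proper. Hence $g_*f_*$ is the identity on $H_*^{\mathrm{lf}}(L)$. ∎

**Proposition 8.** *The stabilizer $P$ of any vertex $v$ of $\mathcal C$ is a finitely generated free group.*

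*Proof.* The group $P$ is quasiconvex, so it is a torsion-free hyperbolic group. It therefore has a finite classifying space, whose universal cover we call $L$.

Suppose $P$ is not free. By Dunwoody's theorem [Dun], a torsion-free group of cohomological dimension at most $1$ over $\mathbb F_2$ is free. Since $P$ acts freely on $X$, its cohomological dimension over $\mathbb F_2$ is therefore exactly $2$. It follows that
$$H^2_c(L;\mathbb F_2)=H^2(P;\mathbb F_2P)\ne0$$
(see [Br, VIII.6–7]). Taking duals gives $H_2^{\mathrm{lf}}(L)\ne0$.

Choose a $P$-equivariant map $L\to X$. Its image lies in a $P$-cocompact subcomplex $B$, and $H_2^{\mathrm{lf}}(B)\ne0$ by Lemma 7. So there is a nonempty set $F$ of cells such that:

- every edge lies on an even number of cells of $F$;
- all cells of $F$ lie within bounded distance of the orbit $Po$.

Choose a wall $W$ with a chord in some cell of $F$. Let $z$ be the set of chords of $W$ lying in cells of $F$. At a vertex of $W$, each cell containing that midpoint contributes exactly one chord. Thus $z$ is a nonzero locally finite 1-cycle in $W$. Since $W$ is one-dimensional,
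$$[z]\ne0\quad\text{in }H_1^{\mathrm{lf}}(W).$$

Subdivide $X$ along $W$. Let $X^-$ be the halfspace not chosen by $v$, and let $F^-$ be the part of $F$ in $X^-$. Then $F^-$ is a locally finite 2-chain with $\partial F^-=z$.

We claim that $F^-$ lies within bounded distance of $W$. Every point $x$ of $F^-$ is joined by a path of bounded length to a point $go$ with $g\in P$. If $go\notin X^-$, this path meets $W$. If $go\in X^-$, then $g^{-1}W$ is one of the finitely many walls for which the halfspace chosen by $v=g^{-1}v$ does not contain $o$. In that case $\operatorname{dist}(go,W)=\operatorname{dist}(o,g^{-1}W)$ is bounded independently of $g$. This proves the claim.

Let $H$ be the stabilizer of $W$. By the claim, $W\cup F^-$ lies in an $H$-cocompact subcomplex $B'$ of the subdivided complex. So $[z]$ vanishes in $H_1^{\mathrm{lf}}(B')$. Since $W$ is contractible, this contradicts Lemma 7 for the inclusion $W\to B'$. ∎

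Every cube stabilizer in $\mathcal C$ is quasiconvex and has a subgroup of finite index fixing a vertex. By Proposition 8 it is finitely generated and virtually free, hence virtually special. The Groves–Manning theorem shows that $\Gamma$ is virtually special.

A hyperbolic group acts properly and cocompactly on a CAT(0) cube complex whenever a subgroup of finite index does ([Wi, Lemma 7.14]; see also [BW]). So $\Gamma$ has such an action. The action is free because $\Gamma$ is torsion-free. This proves Theorem C. ∎

## 6. Proof of Theorem A

Fix $d<1/4$, and let $X$ be the Cayley complex of the random presentation. The following facts are known to hold a.a.s.

1. The complex $X$ is contractible [Gr, Ol04].
2. For each fixed $\eta>0$, every reduced van Kampen diagram with $m$ faces has boundary length at least $(1-2d-\eta)\ell m$. The Cayley graph is $D_0\ell$-hyperbolic, where $D_0$ depends only on $d$ [Ol07].
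3. Boundaries of cells embed, and any nonempty intersection of two cells is connected ([OW, §1]; see also [MP, §2]).

We also need the non-planar isoperimetric inequality of Odrzygóźdź (see [Od] and [MP, §2]). We include the short proof, which follows Ollivier's counting argument.

**Lemma 9.** *For fixed $K$ and $\eta>0$, a.a.s. every set $Y$ of at most $K$ cells of $X$ satisfies $|E(Y)|\ge(1-d-\eta)\ell|Y|$.*

*Proof.* Assume fact 3. Let $r_1,\dots,r_h$ be the distinct relators labelling the cells of $Y$, with multiplicities $\mu_1\ge\dots\ge\mu_h$. The *pattern* of $Y$ records the relator index of each cell. For each pair of cells, it also records the positions and relative orientation of their common arc. The number of patterns is polynomial in $\ell$.

The cells through a given edge meet it in distinct pairs (relator index, position). Mark all these incidences except the lexicographically first. There are $\ell|Y|-|E(Y)|$ marks in total. Let $\kappa_i$ be the largest number of marks on a cell of index $i$.

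Given the pattern, a marked letter of $r_i$ is determined by an earlier letter of $r_1,\dots,r_i$. So there are at most $2^iq^{i\ell-\kappa_1-\dots-\kappa_i}$ possibilities for $(r_1,\dots,r_i)$. Each is contained in $R$ with probability $O(q^{(d-1)i\ell})$. By a union bound, a.a.s. every pattern that occurs satisfies
$$\kappa_1+\dots+\kappa_i\le(d+\eta)i\ell\qquad\text{for all }i.$$
Since the $\mu_i$ are nonincreasing, summation by parts gives
$$\ell|Y|-|E(Y)|\le\sum_i\mu_i\kappa_i\le(d+\eta)\ell|Y|.\qquad∎$$

Subdivide every edge of $X$ into four edges. Set
$$k=\ell,\qquad\varepsilon=\frac{1-4d}{2},\qquad\eta=\frac{1-4d}{8}.$$
Fact 2 gives (H1), with $D$ depending only on $d$. Every mod 2 cycle is an edge-disjoint union of embedded cycles, and each of these bounds a reduced diagram. Since $1-2d-\eta>1/2$, fact 2 also gives (H2).

The constant $K=K(\varepsilon,D)$ does not depend on $\ell$. Lemma 9 therefore gives (H3), because $4(1-d-\eta)=3+\varepsilon$. So Theorem C applies a.a.s. ∎

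## 7. Proof of Theorem B

As in Oppenheim's work [Op], we average a harmonic cocycle over reduced words. To reach the critical density, we use the individual increments of the cocycle and all cyclic shifts of the relators. The increments are uniformly bounded, so Grothendieck's inequality can replace a spectral estimate.

Let $S=\{s_1^{\pm1},\dots,s_n^{\pm1}\}$. We use two standard results.

- **Shalom's theorem** ([Sh]; see also [Op, §5]). If the group $\Gamma$ generated by $S$ does not have (T), then there are an orthogonal representation $\pi$ and a nonzero cocycle $c$, satisfying $c(gh)=c(g)+\pi(g)c(h)$, such that $\sum_{a\in S}c(a)=0$.
- **Grothendieck's inequality.** There is an absolute constant $K_G$ such that, for every finite real matrix $(b_{uv})$ and all vectors $\xi_u,\zeta_v$ in the unit ball of a real Hilbert space,
$$\Bigl|\sum b_{uv}\langle\xi_u,\zeta_v\rangle\Bigr|\le K_G\max_{x_u,y_v\in\{\pm1\}}\sum b_{uv}x_uy_v.$$

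Property (T) passes to quotients, so we may assume $\rho\le q^{\ell/4}$. We may then choose the relators independently, since a repetition has probability $o(1)$. Implied constants below depend only on $n$.

### A discrepancy estimate

For a nonempty reduced word $w$, let $\nu(w)$ be the number of pairs $(r,i)\in R\times\mathbb Z/\ell$ such that $w$ occurs in the cyclic word $r$ starting at position $i$.

Let $1\le h\le\ell/2$, and let $w$ be reduced of length $h+1$. Write $w^-$ for $w$ with its last letter deleted. Split $w=uv$ with $|u|=\lceil(h+1)/2\rceil$. Define
$$b(w)=\nu(w)-\frac{\nu(w^-)}q,\qquad\Theta_h=\max_{x_u,y_v\in\{\pm1\}}\sum_{|w|=h+1}b(w)\,x_uy_v.$$

**Lemma 10.** *The quantity $\frac1{\rho\ell}\sum_{1\le h\le\ell/2}\Theta_h$ tends to $0$ in probability.*

*Proof.* Split $\mathbb Z/\ell$ into eight intervals $J$ of length at most $\lceil\ell/8\rceil$. Define $b^J$ and $\Theta_h^J$ by counting only occurrences that start in $J$. Since $\Theta_h\le\sum_J\Theta_h^J$, it suffices to treat one interval $J$.

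All the $\Theta_h^J$ depend only on a fixed window of $L\le5\ell/8+1$ cyclically consecutive letters in each relator.

Let $Q$ be the matrix on $S$ with $Q(a,a')=1/q$ for $a'\ne a^{-1}$, and $Q(a,a^{-1})=0$. It is symmetric, and its eigenvalues on the orthogonal complement of the constants are $\pm1/q$. So $Q^j(a,a')=\frac1{2n}+O(q^{-j})$.

The number of ways to complete a given reduced window to a cyclically reduced word is $q^{\ell-L+1}$ times an entry of $Q^{\ell-L+1}$. Hence the law of the window is within total variation distance $O(q^{-3\ell/8})$ of that of a uniform reduced word. As $\rho q^{-3\ell/8}\to0$, we may replace the $\rho$ windows by independent uniform reduced words.

Fix $h$ and the signs, and write $\chi(w)=x_uy_v$. If $a_i$ denotes the letter of $r$ in position $i$, then
$$\sum_wb^J(w)\chi(w)=\sum_r\sum_{i\in J}\Bigl(\chi(a_i\cdots a_{i+h})-\frac1q\sum_{a\ne a_{i+h-1}^{-1}}\chi(a_i\cdots a_{i+h-1}a)\Bigr).$$
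Reveal the letters in order, one window after another. The right side is then a sum of at most $\rho\ell$ martingale differences, each bounded by $2$ in absolute value. By the Azuma–Hoeffding inequality it is sub-Gaussian, with variance parameter at most $4\rho\ell$.

There are $2^{O(q^{h/2})}$ choices of signs. The standard bound for a maximum of sub-Gaussian variables gives
$$\mathbb E\,\Theta_h^J=O\Bigl(\sqrt{\rho\ell\,q^{h/2}}\Bigr).$$
Summing over $h\le\ell/2$ gives $O\bigl(\sqrt{\rho\ell\,q^{\ell/4}}\bigr)=o(\rho\ell)$. Markov's inequality completes the proof. ∎

Each letter of a relator is uniformly distributed on $S$, the relators are independent, and $\rho\to\infty$. By Chebyshev's inequality and Lemma 10, a.a.s.
$$\nu(a)\ge\frac{\rho\ell}{4n}\quad\text{for all }a\in S,\qquad\frac{3K_G}{\rho\ell}\sum_h\Theta_h<\frac1{4n}.\tag{13}$$

### These inequalities imply property (T)

Suppose that (13) holds and $\Gamma$ does not have (T). Take $\pi$ and $c$ from Shalom's theorem, normalized so that $\max_{a\in S}\|c(a)\|=1$. For a reduced word $w=a_0\cdots a_h$ define
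$$\phi(w)=\bigl\langle c(a_0),\ \pi(a_0\cdots a_{h-1})c(a_h)\bigr\rangle,$$
and put
$$G_h=\frac1{\rho\ell}\sum_{|w|=h+1}\nu(w)\phi(w).$$
By (13), $G_0\ge1/(4n)$.

For every $a\in S$, harmonicity and the cocycle identity give
$$\sum_{a'\ne a^{-1}}\pi(a)c(a')=-\pi(a)c(a^{-1})=c(a).$$
So the sum of $\phi$ over the reduced one-letter extensions of a word equals $\phi$ of that word. Therefore, for $1\le h\le\ell/2$,
$$e_h:=G_h-\frac{G_{h-1}}q=\frac1{\rho\ell}\sum_{|w|=h+1}b(w)\phi(w).$$
If $w=uv$, then $\phi(w)=\langle\pi(u)^{-1}c(a_0),\ \pi(v^-)c(a_h)\rangle$. The first vector depends only on $u$ and the second only on $v$. Both have norm at most $1$. Grothendieck's inequality gives
$$|e_h|\le\frac{K_G\Theta_h}{\rho\ell}.$$
Solving the recursion for $G_h$ gives
$$G_h\ge-\sum_{j=1}^hq^{j-h}|e_j|.$$

Now let $r=a_1\cdots a_\ell$ be a relator, and put $\xi_i=\pi(a_1\cdots a_{i-1})c(a_i)$. Then $\sum_i\xi_i=c(r)=0$. Since $\pi(r)$ is the identity, $\langle\xi_i,\xi_{i+h}\rangle=\phi(a_i\cdots a_{i+h})$ with indices mod $\ell$. Expanding $\|\sum_i\xi_i\|^2=0$ and summing over $R$ gives
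$$0=G_0+\sum_{1\le h\le\ell/2}\theta_hG_h,$$
where $\theta_h=2$ for $h<\ell/2$, and $\theta_{\ell/2}=1$ if $\ell$ is even. Since $q\ge3$, the right side is at least
$$\frac1{4n}-3\sum_j|e_j|,$$
which is positive by (13). This contradiction proves Theorem B. ∎
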